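\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[dvipsnames]{xcolor}
\usepackage{hyperref}
\setenumerate{label=\textup{(\roman*)},noitemsep,leftmargin=*}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proofclaim}{\begin{proof}[Proof of the claim]%
\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}

\newcommand{\defin}[1]{\emph{\textcolor{ForestGreen}{#1}}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\torso}{torso}
\DeclareMathOperator{\name}{name}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}
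\title[Certifying and recognizing minor-closed classes]
{Certifying and recognizing minor-closed classes via local reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every minor-closed class of graphs has a proof labeling scheme
with certificates of $\Oh(\log n)$ bits. This answers a question of Feuilloley,
Fraigniaud, Montealegre, Rapaport, R\'emila, and Todinca, and the bound is
optimal already for forests. We also prove that every minor-closed class can be
recognized in linear time. Both results come from one structural statement. A
graph with no $K_h$ minor can be shrunk by a constant factor through
simultaneous reductions of bounded size that preserve all minors on at most $h$
vertices and create no vertex of large degree. We describe these reductions by
viewing small pieces of the graph as annotated graphs.
\end{abstract}

\maketitle

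\section{Introduction}\label{sec:intro}

By the Graph Minor Theorem of Robertson and Seymour~\cite{GM20}, every
minor-closed class of graphs is described by finitely many excluded minors. Thus
a graph lies outside such a class exactly when it contains a model of one of a
few fixed graphs. In this paper, we study how cheaply one can establish that no
such model exists. We consider two settings, one distributed and one sequential.

In the distributed setting, a connected $n$-vertex graph $G$ is a network. Its
vertices have distinct identifiers from $\{1,\dots,N\}$, where $N\geq n$ is
polynomial in $n$. A prover gives each vertex a bit string, called its
\defin{certificate}. Each vertex reads its own identifier, its own certificate,
and the certificates of its neighbors, and then accepts or rejects. Such a
decision rule is a \defin{proof labeling scheme}~\cite{KKP} for a class $\calC$
if the prover can make all vertices accept exactly when $G\in\calC$. The
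\defin{size} of the scheme is the certificate length that the prover needs.

Feuilloley, Fraigniaud, Montealegre, Rapaport, R\'emila, and
Todinca~\cite{planar} gave a scheme of size $\Oh(\log n)$ for planar graphs, and
asked whether this extends to all minor-closed classes. The answer is known to
be positive for graphs on a fixed surface~\cite{genus,EL} and for several small
excluded minors~\cite{BFP}. For minor-closed classes of bounded treewidth,
Fraigniaud, Montealegre, Rapaport, and Todinca~\cite{FMRT} obtained size
$\Oh(\log^2 n)$, and Cook, Kim, and Masa\v{r}\'ik~\cite{CKM} improved this to
$\Oh(\log n)$. Esperet and Norin~\cite{EN} solved an approximate version of the
problem, where only graphs far from the class must be rejected. To our
knowledge, no polylogarithmic bound was known in general. We answer the question.

\begin{theorem}\label{thm:cert}
Every minor-closed class of graphs has a proof labeling scheme of size
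$\Oh(\log N)=\Oh(\log n)$.
\end{theorem}

Certificates of $\Omega(\log n)$ bits are necessary for forests and for planar
graphs~\cite{GS,planar}, so the bound cannot be improved.

We now turn to the sequential setting. Robertson and Seymour~\cite{GM13}
recognize every minor-closed class in cubic time. Kawarabayashi, Kobayashi, and
Reed~\cite{KKR} reduced this to quadratic time. The best general bound that we
know of is $n^{1+o(1)}$, due to Korhonen, Pilipczuk, and Stamoulis~\cite{KPS}.
Linear time was achieved for planar graphs~\cite{HT}, for graphs on a fixed
surface~\cite{Mohar}, and for classes of bounded treewidth~\cite{Bod}. It can be
achieved for every class.

\begin{theorem}\label{thm:linear}
For every minor-closed class $\calC$, there is a deterministic algorithm that
decides whether a given graph $G$ belongs to $\calC$ in time
$\Oh(|V(G)|+|E(G)|)$.
\end{theorem}

Theorem~\ref{thm:linear} is proved in Section~\ref{sec:linear}, and
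Theorem~\ref{thm:cert} in Section~\ref{sec:cert}. The hidden constants depend on
the class. Our proofs use well-quasi-ordering and give no explicit bound on them.

\subsection{Torsos and local reductions}

We adopt the terminology of Dumas, Hodor, Mazur, Micek, Rambaud, and
Stamoulis~\cite{torso}. An \defin{annotated graph} is a pair $(G,S)$ with
$S\subseteq V(G)$. For $S'\subseteq V(G)$, the \defin{torso} $\torso_G(S')$
arises from $G[S']$ by turning the neighborhood of each component of $G-S'$ into
a clique. The idea developed in~\cite{torso} is to measure $(G,S)$ by the
simplest torso on a \emph{superset} of $S$. For instance, the \defin{torso
treewidth} $\tw(G,S)$ is the least treewidth of $\torso_G(S')$ over all sets
$S'$ with $S\subseteq S'\subseteq V(G)$.

We consider a piece of a large graph, annotated by the set $S$ through
which it meets the rest. Suppose that no deletion or contraction inside the
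piece preserves the small minors of every graph that could surround it. Then the
torso treewidth of each part of the piece is sublinear in the size of its
boundary. This lets us enlarge $S$ to a set $S'$ of size $\Oh(|S|)$ such that
every clique filled in by the torso has bounded size. Only boundedly many
vertices can hide behind each of these cliques, so the whole piece has
$\Oh(|S|)$ vertices.

On the other hand, a graph with an excluded minor falls apart into pieces of
bounded size with a very small total boundary. It follows that linearly many
places admit a reduction, and that each reduction is justified by a subgraph of
bounded size. So $\Oh(\log n)$ rounds of reductions shrink the graph to constant
size.

Certifying each round separately would cost $\Oh(\log^2 n)$ bits. To save a
logarithmic factor, we arrange that no contraction creates a vertex of large
degree. Then what a vertex has to know about one round can be written in
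$\Oh(1)$ bits, relative to what it knows about the next round.

\subsection{Certifying torso parameters}

For a class $\calC$, let $\calC^\bullet$ consist of the annotated graphs $(G,S)$
such that $\torso_G(S')\in\calC$ for some $S'\supseteq S$, as in~\cite{torso}.
Here $G$ itself may contain arbitrarily large cliques. In an annotated network,
each vertex also knows whether it belongs to $S$.

\begin{corollary}\label{cor:torso}
For every minor-closed class $\calC$, the class $\calC^\bullet$ has a proof
labeling scheme of size $\Oh(\log n)$.
\end{corollary}

In particular, a fixed upper bound on any torso parameter studied
in~\cite{torso} can be certified with $\Oh(\log n)$ bits.

\subsection{Other related results}

Our main external tool is the irrelevant vertex technique of Robertson and
Seymour~\cite{GM13}, in the form given by Baste, Sau, and Thilikos~\cite{BST}.
They proved that a boundaried graph with an excluded minor can be replaced by an
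equivalent one whose size is linear in the size of the boundary.
Section~\ref{sec:reduced} follows the plan of their proof. We give the argument
because we need the replacement to be a contraction away from the boundary.

Recognition by repeated reductions of bounded size goes back to Arnborg,
Courcelle, Proskurowski, and Seese~\cite{ACPS}, who treated classes of bounded
treewidth; see also~\cite{BdF}. Our encoding of the certificates is inspired by
the adjacency labels that Bonnet, Geniet, Kim, Thomass\'e, and
Watrigant~\cite{tww} build from short contraction sequences.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $[k]=\{1,\dots,k\}$. For $D\subseteq V(G)$,
let $N(D)$ be the set of vertices outside $D$ with a neighbor in $D$, and let
$N[D]=D\cup N(D)$. A set of vertices is \defin{connected} if it is nonempty and
induces a connected subgraph. We identify components with their vertex sets. For
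a connected set $Y$, the graph $G/Y$ arises by contracting $Y$ to one vertex.

Our results are trivial for the class of all graphs. So we fix any other
minor-closed class $\calC$, and an integer $h\geq2$ such that every excluded
minor of $\calC$ has at most $h$ vertices. Note that $K_h\notin\calC$. All
constants below depend only on $h$, unless stated otherwise. We write
$G\equiv G'$ if $G$ and $G'$ have the same minors on at most $h$ vertices. Both
membership in $\calC$ and the absence of a $K_h$ minor are invariant under
$\equiv$.

The next two lemmas are standard.

\begin{lemma}\label{lem:sparse}
There is a positive integer $K$ such that for every $K_h$-minor-free graph $G$
and every $X\subseteq V(G)$,
\begin{enumerate}
\item $|E(G)|\leq K|V(G)|$;
\item $\sum_{D\in\calD}|N(D)|\leq K(|X|+|\calD|)$ for every family $\calD$ of
components of $G-X$;
\item the components of $G-X$ have at most $K(|X|+1)$ distinct neighborhoods,
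and at most $K|X|$ of these components have $h$ or more neighbors.
\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Mader~\cite{Mader}, there is an integer $d$ such that every
$K_h$-minor-free graph $G$ has at most $d|V(G)|$ edges. This gives (i). It also
gives (ii), after we contract the members of $\calD$ and delete the other
components.

For (iii), start with $J=G[X]$ and go through the components $D$ of $G-X$. If
$N(D)$ contains two vertices that are nonadjacent in $J$, then use $D$ to add
one such edge to $J$. The final graph $J$ is a minor of $G$, so at most $d|X|$
components are used. The neighborhood of every other component is a clique of
$J$, and thus has fewer than $h$ vertices. Since $J$ is $2d$-degenerate, it has
at most $4^d|X|+1$ cliques. Take $K=d+4^d$.
\end{proof}

\begin{lemma}[\cite{AST,LT}]\label{lem:shatter}
For every $\varepsilon>0$, there is an integer $r$ such that every $n$-vertex
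$K_h$-minor-free graph $G$ has a set $X$ of at most $\varepsilon n$ vertices for
which every component of $G-X$ has at most $r$ vertices.
\end{lemma}

Torso treewidth provides separators that are balanced for the annotated set.

\begin{obs}\label{obs:balanced}
Let $(G,S)$ be an annotated graph. There is a partition $(V_1,Z,V_2)$ of $V(G)$,
with possibly empty parts, such that $|Z|\leq\tw(G,S)+1$, no edge joins $V_1$ to
$V_2$, and $|V_j\cap S|\leq\frac23|S|$ for each $j\in[2]$.
\end{obs}

\begin{proof}
With $\tw(G)$ in place of $\tw(G,S)$, this is a well-known property of
treewidth~\cite{GM2}. Apply it to an optimal torso $\torso_G(S')$ and the set
$S$. The neighborhood of a component of $G-S'$ is a clique of the torso, so it
misses $V_1$ or $V_2$. Add the component to the other of these two sets.
\end{proof}

Two connected sets $Q,Q'\subseteq V(G)$ are \defin{twins} if $N(Q)=N(Q')$ and
some isomorphism from $G[N[Q]]$ to $G[N[Q']]$ fixes $N(Q)$ pointwise. Distinct
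twins are distinct components of $G-N(Q)$, and an automorphism of $G$ swaps them
and fixes all other vertices. Let $M=h^2+h$.

\begin{lemma}\label{lem:twins}
Let $G$ be any graph, and let $Q$ be a connected set with $|N(Q)|<h$. If $Q$ has
at least $M$ twins other than itself, then $G-Q\equiv G$.
\end{lemma}

\begin{proof}
Consider a model in $G$ of a graph $H$ with at most $h$ vertices. Choose a
spanning tree of each branch set, and one edge of $G$ for each edge of $H$. Mark
the ends of the chosen edges and one vertex of each branch set. At most $h^2$
vertices are marked. Prune the trees until all their leaves are marked, and let
$T$ be their union.

Suppose that a twin of $Q$ meets $T$ but has no marked vertex. Then it contains
the interior of a path of $T$ between two vertices of $N(Q)$. For different
twins these paths are internally disjoint. Since $T$ is a forest, there are
fewer than $h$ of them. Hence fewer than $M$ twins meet $T$, and some twin
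$Q'\neq Q$ avoids $T$. Swapping $Q$ and $Q'$ gives a model of $H$ in $G-Q$.
\end{proof}

\section{Reduced annotated graphs}\label{sec:reduced}

A graph $G'$ is an \defin{extension} of an annotated graph $(G,S)$ if $G$ is an
induced subgraph of $G'$ and no vertex of $V(G)\setminus S$ has a neighbor in
$V(G')\setminus V(G)$. We stress that $G'$ may have a $K_h$ minor.

A vertex $v\in V(G)\setminus S$ is \defin{irrelevant} if $G'-v\equiv G'$ for
every extension $G'$. A connected set $Y\subseteq V(G)\setminus S$ is
\defin{contractible} if $G'/Y\equiv G'$ for every extension $G'$. We call
$(G,S)$ \defin{reduced} if it has no irrelevant vertex and no contractible set
of size two.

For $D\subseteq V(G)$, we write $G\langle D\rangle$ for the annotated graph
$(G[N[D]],N(D))$. If $D\cap S=\emptyset$, then every extension of $(G,S)$ is an
extension of $G\langle D\rangle$. This gives the following.

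\begin{obs}\label{obs:inherit}
If $(G,S)$ is reduced and $D\subseteq V(G)\setminus S$, then $G\langle D\rangle$
is reduced.
\end{obs}

The goal of this section is to bound the size of a reduced annotated graph by a
linear function of $|S|$. We use the following result as a black box.

\begin{theorem}[Baste, Sau, and Thilikos~\cite{BST}]\label{thm:BST}
There is an integer $\lambda\geq1$ such that for every real $k\geq1$, if $G$ is
$K_h$-minor-free, $|S|\leq k$, and $(G,S)$ has no irrelevant vertex, then
$\tw(G)+1\leq\lambda\sqrt k$.
\end{theorem}

In~\cite{BST}, annotated graphs appear as boundaried graphs, and extensions as
gluings with compatible boundaried graphs. The statement above joins two results
of that paper. First, if $S$ avoids the compass of a sufficiently large
homogeneous flat wall with a bounded apex set, then there is an irrelevant
vertex. Second, a $K_h$-minor-free graph in which $k$ vertices meet the
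compasses of all such walls has treewidth $\Oh(\sqrt k)$.

\subsection{Enlarging the annotated set}

Let $t=192\lambda^2$.

\begin{lemma}\label{lem:torso}
Let $(G,S)$ be reduced, with $G$ being $K_h$-minor-free. There is a set
$S'\supseteq S$ with $|S'|\leq2|S|+t$ such that every component of $G-S'$ has at
most $t$ neighbors.
\end{lemma}

\begin{proof}
We prove the following statement. For every real $k\geq t/3$ and every
$D\subseteq V(G)\setminus S$ with $|N(D)|\leq k$, there is $Z\subseteq D$ with
$|Z|\leq k-8\lambda\sqrt k$ such that every component of $G[D\setminus Z]$ has
at most $t$ neighbors in $G$. The lemma follows by taking $D=V(G)\setminus S$,
$k=|S|+t$, and $S'=S\cup Z$.

We use induction on $\lfloor k\rfloor$. If $k\leq t$, then $Z=\emptyset$ works,
as $k\geq64\lambda^2$. Suppose that $k>t$. By Observation~\ref{obs:inherit} and
Theorem~\ref{thm:BST}, the torso treewidth of $G\langle D\rangle$ is at most
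$\lambda\sqrt k-1$. Let $(V_1,Z_0,V_2)$ be the partition of $N[D]$ given by
Observation~\ref{obs:balanced}. Choose reals $k_1,k_2\in[k/3,2k/3]$ with
$k_1+k_2=k$ and $|V_j\cap N(D)|\leq k_j$. For $D_j=D\cap V_j$, we have
\[
|N(D_j)|\leq k_j+\lambda\sqrt k\leq\tfrac34k.
\]
Apply the induction hypothesis to $D_j$ and $k_j+\lambda\sqrt k$, obtaining
$Z_j$. Let $Z=(Z_0\cap D)\cup Z_1\cup Z_2$. Every component of
$G[D\setminus Z]$ is a component of $G[D_1\setminus Z_1]$ or of
$G[D_2\setminus Z_2]$. Since $\sqrt{k_1}+\sqrt{k_2}\geq1.39\sqrt k$, we get
\[
|Z|\leq k+3\lambda\sqrt k-8\lambda\big(\sqrt{k_1}+\sqrt{k_2}\big)
\leq k-8\lambda\sqrt k.\qedhere
\]
\end{proof}

\subsection{Behind the cliques of the torso}

Fix a finite set $S$. For graphs $J$ and $G$ whose vertex sets contain $S$,
write $J\preceq_S G$ if $J$ has a model in $G$ in which the branch set of each
$s\in S$ contains $s$. By the labeled version of the Graph Minor
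Theorem~\cite{GM23}, the relation $\preceq_S$ is a well-quasi-order.

\begin{lemma}\label{lem:bounded}
There is an integer $m$ such that every reduced $(G,S)$ with $|S|\leq t$
satisfies $|V(G)\setminus S|\leq m$.
\end{lemma}

\begin{proof}
Let $\Phi(G)$ be the set of graphs $J\preceq_S G$ with at most $|S|+h$ vertices,
taken up to isomorphisms fixing $S$ pointwise. There are finitely many possible
sets $\Phi$. For each of them, the graphs $G$ with $\Phi(G)\supseteq\Phi$ have
finitely many $\preceq_S$-minimal members. Thus there is a constant $m_0$ such
that for every $(G,S)$ with $|S|\leq t$, some $J\preceq_S G$ has at most $m_0$
vertices and satisfies $\Phi(J)=\Phi(G)$.

Let $m=m_0^2$, and suppose that $|V(G)\setminus S|>m$. Take a model of $J$ in
$G$, a spanning tree of each branch set, and one edge of $G$ for each edge of
$J$. Mark the ends of these edges and one vertex of each branch set, using the
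vertex of $S$ if there is one. Prune the trees until all their leaves are marked.

At most $m$ vertices are marked, so some $v\notin S$ is unmarked. If $v$ is in
none of the trees, let $G^*=G-v$. Otherwise, $v$ has at least two neighbors in
its tree. The tree contains at most one vertex of $S$, so one of these
neighbors, say $u$, is outside $S$. In this case, let $G^*=G/\{u,v\}$. In both
cases $J\preceq_S G^*$, and so $\Phi(G^*)=\Phi(G)$.

Let $G'$ be an extension of $(G,S)$, and let $F=G'-(V(G)\setminus S)$. It
remains to show that $G^*\cup F\equiv G'$, for then $(G,S)$ is not reduced.
Consider a model in $G'$ of a graph $H$ with at most $h$ vertices. For each
branch set $B$, every component of $G[B\cap V(G)]$ either meets $S$ or equals
$B$. Split each component that meets $S$ into connected sets with exactly one
vertex of $S$ each, and keep the other components whole. Add a singleton for
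each unused vertex of $S$.

Contracting all these sets and deleting the other vertices of $G$ gives a graph
$J_0\in\Phi(G)$ such that $H$ is a minor of $J_0\cup F$. Since
$J_0\preceq_S G^*$, the graph $H$ is a minor of $G^*\cup F$.
\end{proof}

\begin{corollary}\label{cor:edge}
There is an integer $c\geq1$ with the following property. Let $D$ be a connected
set in a $K_h$-minor-free graph $G$. If $|D|>c(|N(D)|+1)$, then
$G\langle D\rangle$ has a contractible set of size two.
\end{corollary}

\begin{proof}
First, consider any reduced $(G_0,S)$ with $G_0$ being $K_h$-minor-free, and
take $S'$ from Lemma~\ref{lem:torso}. Group the components of $G_0-S'$ by their
neighborhoods. By Lemma~\ref{lem:sparse}, there are at most $K(|S'|+1)$ groups.
By Observation~\ref{obs:inherit} and Lemma~\ref{lem:bounded}, the union of each
group has at most $m$ vertices. Hence
$|V(G_0)|\leq|S'|+mK(|S'|+1)\leq c(|S|+1)$ for a suitable constant $c\geq1$.

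It follows that $G\langle D\rangle$ is not reduced. If it has an irrelevant
vertex $v$, then let $u$ be a neighbor of $v$ in $D$. For every extension $G'$,
the graph $G'-v$ is a subgraph of $G'/\{u,v\}$. Thus $\{u,v\}$ is contractible.
\end{proof}

\section{Rounds of local reductions}\label{sec:rounds}

A \defin{round} in a graph $G$ is a family of connected sets, called
\defin{pieces}, that are pairwise disjoint and have no edges between them. Each
piece $Q$ has one of three roles.
\begin{enumerate}
\item A \defin{contracting} piece comes with a set $Y\subseteq Q$ of size at
least two that is contractible in $G\langle Q\rangle$.
\item A \defin{kept} piece is subject to no further condition.
\item A \defin{deleted} piece satisfies $|N(Q)|<h$ and has at least $M$ twins
among the kept pieces.
\end{enumerate}
The \defin{result} of the round arises by contracting each set $Y$ and removing
all deleted pieces.

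\begin{lemma}\label{lem:result}
Let $G$ be any graph, and let $G'$ be the result of a round in $G$. Then
$G'\equiv G$. If $G$ is connected, then so is $G'$.
\end{lemma}

\begin{proof}
Perform the operations one at a time. An operation inside one piece does not
change $G\langle Q\rangle$ for any other piece $Q$. So each contraction
preserves the $\equiv$-class by definition, and each deletion preserves it by
Lemma~\ref{lem:twins}. A deletion preserves connectivity, since a connected set
with the same neighborhood remains.
\end{proof}

Given an integer $\Delta$, call a vertex \defin{low} if its degree is at most
$\Delta$, and \defin{high} otherwise. A round is
\defin{$(\Delta,\rho)$-bounded} if
\begin{enumerate}
\item every piece consists of at most $\rho$ vertices, all of them low;
\item $|N(Y)|\leq\Delta$ for every contracted set $Y$; and
\item all vertices of $N(Q)$ are high for every kept or deleted piece $Q$.
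\end{enumerate}

\begin{obs}\label{obs:low}
In a $(\Delta,\rho)$-bounded round, every low vertex that is not deleted becomes
a low vertex of the result. Every kept or deleted piece is a component of the
subgraph induced by the low vertices.
\end{obs}

The following is our main structural statement.

\begin{theorem}\label{thm:round}
There are integers $\Delta\geq\rho\geq2$ and a real $\delta>0$ such that every
$K_h$-minor-free graph $G$ with $n>\rho$ vertices has a $(\Delta,\rho)$-bounded
round with at least $\delta n$ contracting pieces or at least $\delta n$ deleted
pieces.
\end{theorem}

\begin{proof}
Let
\[
s=16cK,\qquad g=M+h,\qquad\tau=s\,2^{s^2+sh},\qquad
\varepsilon=\frac1{100\,csg\tau K}.
\]
Take $r$ from Lemma~\ref{lem:shatter} for this $\varepsilon$. Let
$\rho=\max\{r,sg+1,1/\varepsilon\}$ and $\Delta=4K\rho$.

At most $4Kn/\Delta\leq\varepsilon n$ vertices of $G$ have degree more than
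$\Delta/2$. Add them to the set given by Lemma~\ref{lem:shatter}, and call the
union $X$. Then $|X|+1\leq3\varepsilon n\leq n/8$. Every component of $G-X$ has
at most $r$ vertices, each of degree at most $\Delta/2$ in $G$. Call a component
$D$ \emph{good} if $|D|>c(|N(D)|+1)$, and \emph{small} if $|D|\leq s$.

Suppose first that the good components contain at least $n/8$ vertices, so that
there are at least $n/(8r)$ of them. By Corollary~\ref{cor:edge}, each is a
contracting piece with a set $Y$ of size two. The degree bound gives
$|N(Y)|\leq\Delta$. These pieces form the required round.

Now suppose that the good components contain fewer than $n/8$ vertices. At most
$n/s$ components are neither good nor small. By Lemma~\ref{lem:sparse}(ii),
their total number of vertices is at most
\[
c\big(K(|X|+n/s)+n/s\big)\leq3cK\varepsilon n+2cKn/s\leq n/4.
\]
Hence the small components contain at least $n/2$ vertices, and there are at
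least $n/(2s)$ of them.

Discard the small components with $h$ or more neighbors. For each neighborhood,
the remaining ones form at most $\tau$ classes of twins. Split each class into
\emph{groups} of exactly $g$ components, discarding fewer than $g$ per class. By
Lemma~\ref{lem:sparse}(iii), the number of discarded components is at most
\[
(1+g\tau)K(|X|+1)\leq6g\tau K\varepsilon n\leq n/(4s).
\]
So there are at least $n/(4sg)$ groups.

If at least half of the groups have only high neighbors, then keep $M$ members
of each such group and delete the other $h$. This is the required round.

Otherwise, consider any group whose common neighborhood $A$ contains a low
vertex $b$. Let $Q$ be the union of $\{b\}$ and all members of the group. Let
$Y$ be the union of $\{b\}$ and $h$ of the members. Both sets are connected, and
$Q$ consists of at most $\rho$ low vertices.

\begin{claim}
The set $Y$ is contractible in $G\langle Q\rangle$, and $|N(Y)|\leq\Delta$.
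\end{claim}

\begin{proofclaim}
In every extension $G'$ of $G\langle Q\rangle$, the members of the group are
twins. By Lemma~\ref{lem:twins}, we have
$G'-(Y\setminus\{b\})\equiv G'$. The former graph is a subgraph of $G'/Y$, so
$Y$ is contractible. Next, $b$ has at least $h$ neighbors in $Y$, and every
vertex of $N(Y)$ is adjacent to $b$ or lies in $A$. Thus
$|N(Y)|\leq\Delta-h+|A|\leq\Delta$.
\end{proofclaim}

We have obtained at least $n/(8sg)$ candidate pieces $Q$. Each vertex lies in at
most $\Delta$ of them, since a low vertex is adjacent to at most $\Delta$
groups. Moreover, $|N[Q]|\leq\rho(\Delta+1)$. Hence each candidate meets or is
adjacent to at most $\rho\Delta(\Delta+1)$ candidates. A greedy choice gives a
round with at least $n/(8sg\rho\Delta(\Delta+1))$ contracting pieces.
\end{proof}

From now on, $\Delta$, $\rho$, and $\delta$ are the constants of
Theorem~\ref{thm:round}.

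\section{Recognition in linear time}\label{sec:linear}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We work in the word RAM model. The algorithm contains two finite tables. One
lists the members of $\calC$ with at most $\rho$ vertices. The other lists the
contractible sets of all annotated graphs with at most $\rho(\Delta+1)$ vertices.

If the current graph $G$ has $n\leq\rho$ vertices, then we answer from the first
table. Otherwise, we try to compute an orientation of $G$ with outdegrees at
most $2K$, by repeatedly removing a vertex of degree at most $2K$. If this
fails, then $G$ has a $K_h$ minor and we reject. If it succeeds, then $G$ has
$\Oh(n)$ edges and adjacency can be tested in constant time. We now compute two
rounds.

For the first round, list all connected sets $Q$ of at most $\rho$ low vertices.
There are $\Oh(n)$ of them, and each $G\langle Q\rangle$ can be built in
constant time. Use the second table to find those $Q$ with a contractible set
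$Y$ satisfying $|Y|\geq2$ and $|N(Y)|\leq\Delta$. Greedily choose a maximal
family of these sets that are pairwise disjoint and nonadjacent. Each
contracting piece of any $(\Delta,\rho)$-bounded round meets $N[Q]$ for some
chosen $Q$. So such a round has at most $\rho(\Delta+1)$ times as many
contracting pieces as ours.

For the second round, consider the components of the subgraph induced by the low
vertices that have at most $\rho$ vertices and fewer than $h$ neighbors. The
twin class of such a component is determined by its sorted list of neighbors and
a constant number of further bits. Hence radix sort finds the classes in time
$\Oh(n)$. In each class with more than $M$ members, keep $M$ and delete the
rest. By Observation~\ref{obs:low}, no $(\Delta,\rho)$-bounded round deletes
more pieces.

Let $\delta'=\delta/(\rho(\Delta+1))$. If neither round decreases the number of
vertices by at least $\delta'n$, then $G$ has a $K_h$ minor by
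Theorem~\ref{thm:round}, and we reject. Otherwise, we replace $G$ by the result
of the better round, renumber its vertices, and repeat.

By Lemma~\ref{lem:result}, the answer is correct. Apart from reading the input,
each iteration takes time linear in the current number of vertices. This number
decreases geometrically, so the total time is linear.
\end{proof}

\section{Certificates of logarithmic size}\label{sec:cert}

We first describe the certificates of a graph in $\calC$, without regard to
their length. We then give the checks and prove that they are sound. Finally, we
encode the certificates in $\Oh(\log N)$ bits.

\subsection{The certificates}

Let $G\in\calC$ be connected. Theorem~\ref{thm:round} and
Lemma~\ref{lem:result} give connected graphs $G=G_0,G_1,\dots,G_R$ in $\calC$,
where $R=\Oh(\log n)$ and $|V(G_R)|\leq\rho$. For $i<R$, the graph $G_{i+1}$ is
the result of a $(\Delta,\rho)$-bounded round in $G_i$, which we call round $i$.

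We regard each vertex of $G_i$ as a connected subset of $V(G)$ and call it a
\defin{node of level $i$}. Two nodes are adjacent in $G_i$ exactly when an edge
of $G$ joins them. By Observation~\ref{obs:low}, every high node is a singleton.

A node of level $i<R$ that is not deleted in round $i$ lies in a node of level
$i+1$, called its \defin{parent}. Each node has at most $\rho$ children. The
nodes without a parent are \defin{terminal}, and they partition $V(G)$. Let
$\ell(v)$ be the level of the terminal node containing $v$. We say that $v$ is
\defin{alive} at the levels $0,\dots,\ell(v)$.

Build a spanning forest $F$ of $G$ as follows. Whenever a set $Y$ of nodes is
contracted, add $|Y|-1$ edges of $G$ that connect these nodes. Then every node
induces a subtree of $F$, and the components of $F$ are the terminal nodes. Root
each component at any vertex. The \defin{top} of a node is its vertex closest to
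the root.

Every node gets a \defin{name}, which is a sequence. The name of a terminal node
has one term, the identifier of its root. The children of each node are numbered
by distinct elements of $[\rho]$. The name of a child is the name of its parent
followed by its number. The \defin{address} of $v$ is the name of the node
$\{v\}$ of level $0$, so it has $\ell(v)+1$ terms. For $i\leq\ell(v)$, let
$\name_i(v)$ be the address of $v$ without its last $i$ terms. This is the name
of the node of level $i$ that contains $v$.

The certificate of $v$ contains its identifier, its address, the number $R$, its
depth in $F$, and the identifier of its $F$-parent, if there is one. For each
$i\leq\ell(v)$, it also contains the following items, where $U$ is the node of
level $i$ containing $v$. We count $v$ as an $F$-descendant of itself.
\begin{enumerate}
\item If $i<\ell(v)$, the set $I_i(v)$ of the numbers of those children of the
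parent of $U$ whose tops are $F$-descendants of $v$.
\item If $|U|>1$, the set $L_i(v)$ of the names of the neighbors of $U$ in
$G_i$. Also, the subset $J_i(v)$ of the names of those neighbors that have an
edge of $G$ to an $F$-descendant of $v$ in $U$.
\item If $U$ lies in a piece $Q$ of round $i$, a \defin{card}. It shows the
graph $P=G_i[N[Q]]$, the set $Q$, the role of $Q$, and the set $Y$ if $Q$ is
contracting. All nodes on the card are given by their names. If $i=R$, then $v$
holds a \defin{final} card, with $P=G_R$ and $Q=V(P)$.
\end{enumerate}

\subsection{The checks}

A vertex $v$ decodes its own certificate and those of its neighbors, and rejects
if one is malformed. It reads $\ell$ and $\name_i$ from the addresses. It
recognizes its $F$-children as the neighbors that declare $v$ to be their
$F$-parent. Then $v$ makes the following checks. Checks (V2)--(V6) are made for
every $i\leq\ell(v)$, and they concern only neighbors alive at level $i$ and
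cards of level $i$.

\begin{enumerate}[label=\textup{(V\arabic*)}]
\item The identifier in the certificate of $v$ is correct, all neighbors hold
the same $R$, and $\ell(v)\leq R$. If $v$ has no $F$-parent, then its address
starts with its own identifier. Otherwise, its $F$-parent is a neighbor of
smaller depth, and their addresses are distinct but have the same length and the
same first term.

\item If $i<\ell(v)$, then $I_i(v)$ is the \emph{disjoint} union of the
following sets: the sets $I_i(w)$ for the $F$-children $w$ with
$\name_{i+1}(w)=\name_{i+1}(v)$; and the singleton of the last term of
$\name_i(v)$, provided that $v$ has no $F$-parent with the same $\name_i$.

\item Let $E_i(v)$ be the set of values of $\name_i$ on the neighbors of $v$,
other than $\name_i(v)$. If no $F$-neighbor of $v$ has the same $\name_i$, then
$v$ is \defin{single} at level $i$, and it sets $L_i(v)=E_i(v)$. Otherwise, all
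such $F$-neighbors hold the same $L_i$ as $v$, and $J_i(v)$ is the union of
$E_i(v)$ and the sets $J_i(w)$ of those among them that are $F$-children. If
none of them is the $F$-parent of $v$, then also $J_i(v)=L_i(v)$.

\item Suppose that $v$ holds a card with graph $P$ and set $Q$. Then $Q$ is
connected in $P$, $V(P)=N_P[Q]$, $\name_i(v)\in Q$, and
$L_i(v)=N_P(\name_i(v))$. Each neighbor $w$ holds the same card if
$\name_i(w)\in Q$, and holds no card otherwise.

Suppose instead that $v$ holds no card. Then
$L_i(v)\cap V(P)=N_P(\name_i(v))$ for the graph $P$ of each card held by a
neighbor.

\item If $v$ holds a contracting card, then $Y\subseteq Q$, $|Y|\geq2$, and $Y$
is contractible in $(P,V(P)\setminus Q)$. If $v$ holds a deleted card, then
$1\leq|V(P)\setminus Q|<h$. If $v$ holds a final card, then $Q=V(P)$ and
$P\in\calC$.

Suppose that $v$ holds no card and a neighbor holds a deleted card. Then $v$ is
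single at level $i$, and its neighbors hold at least $M$ distinct kept cards
that show twins of this deleted piece.

\item The vertex $v$ holds a final card if and only if $i=R$. For $i<R$, it
holds a deleted card if and only if $i=\ell(v)$.

Let $w$ be a neighbor such that $v$ and $w$ are alive at level $i+1$ and
$\name_i(v)\neq\name_i(w)$. Then $\name_{i+1}(v)=\name_{i+1}(w)$ if and only if
$v$ holds a contracting card whose set $Y$ contains $\name_i(v)$ and
$\name_i(w)$.
\end{enumerate}

The certificates described above pass these checks. Only the part of (V5) on
deleted pieces needs a comment. A deleted piece has a neighbor in $G_i$, since
$G_i$ is connected and the piece has a kept twin. Each such neighbor is a high
node and hence a single vertex of $G$. This vertex is adjacent to a vertex of
every kept twin, so it sees all the required cards.

\begin{lemma}\label{lem:sound}
Let $G$ be any connected graph with any certificates. If all vertices accept,
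then $G\in\calC$.
\end{lemma}

\begin{proof}
By (V1), all vertices agree on $R$, and the declared parents form a rooted
spanning forest $F$. Two vertices lie in the same tree of $F$ exactly when their
addresses have the same first term, and in that case they have the same value of
$\ell$.

Consider the vertices alive at level $i$, together with the edges of $F$ whose
ends have the same $\name_i$. Define the \emph{nodes of level $i$} to be the
components of this forest. Let $G_i$ be the graph on these nodes in which two
nodes are adjacent when an edge of $G$ joins them. By (V1), the nodes of level
$0$ are singletons, so $G_0=G$.

\begin{claim}\label{cl:names}
Distinct nodes of the same level have distinct names.
\end{claim}

\begin{proofclaim}
It suffices to consider one tree of $F$, and we use downward induction on the
level. At its highest level, the tree is a single node. Now let $W$ be a node of
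level $i+1$. By (V2) and induction from the leaves of $F[W]$, the set $I_i(v)$
has one element for each node of level $i$ in $W$ whose top is an $F$-descendant
of $v$. This element is the last term of the name of that node. Taking $v$ to be
the top of $W$ shows that these last terms are distinct. Nodes that lie in
different nodes of level $i+1$ have different names by the induction hypothesis.
\end{proofclaim}

We may therefore identify nodes with their names. By (V3), the set $L_i(v)$ is
exactly the neighborhood in $G_i$ of the node containing $v$.

\begin{claim}\label{cl:cards}
Suppose that some vertex holds a card of level $i$ with graph $P$ and set $Q$.
Then $Q$ is a set of nodes of level $i$, the holders of this card are exactly
the vertices of these nodes, and $P=G_i[N[Q]]$. The sets $Q$ on distinct cards
of level $i$ are disjoint and nonadjacent.
\end{claim}

\begin{proofclaim}
Nodes are connected, so by (V4) all vertices of a node hold the same card or
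none. Let $U$ be a node holding the given card. Then $U\in Q$, and $U$ has the
same neighbors in $P$ and in $G_i$. Its neighbors in $Q$ are thus actual nodes,
and they hold the same card. As $P[Q]$ is connected, this applies to every
member of $Q$.

Hence $V(P)$ is the set $N[Q]$ in $G_i$, and $P$ agrees with $G_i$ on all pairs
meeting $Q$. Each node of $N(Q)$ holds no card, and contains a vertex adjacent
to a holder of the given card. The second part of (V4) at this vertex shows that
$P$ and $G_i$ also agree inside $N(Q)$. The last assertion follows, since each
node holds at most one card and the nodes of $N(Q)$ hold none.
\end{proofclaim}

Let $i<R$. By Claim~\ref{cl:cards} and (V5), the cards of level $i$ describe a
round in $G_i$. Indeed, every deleted piece has a neighboring node, and a vertex
of that node has seen $M$ distinct kept twins.

We show that $G_{i+1}$ is the result of this round. By (V6), the nodes that
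disappear are exactly those in deleted pieces. Each set $Y$ is connected, so by
(V6) its nodes have the same name at level $i+1$. By Claim~\ref{cl:names}, they
lie in one node of level $i+1$. Conversely, consider an edge of $F$ that joins
two nodes of level $i$ within one node of level $i+1$. By (V6), these two nodes
lie in the same set $Y$. Thus no other nodes are merged.

Lemma~\ref{lem:result} now shows that $G_R$ is connected and $G_R\equiv G$.
Every node of $G_R$ holds a final card. By Claim~\ref{cl:cards} and (V5), the
graph on such a card is a component of $G_R$ and belongs to $\calC$. Hence
$G_R\in\calC$, and so $G\in\calC$.
\end{proof}

\subsection{The encoding}

We return to a graph $G\in\calC$ and its intended certificates. A vertex stores
a bounded number of names for each of $\Oh(\log n)$ levels. We show that all of
them fit in the space needed for boundedly many names.

For $i\leq\ell(v)$, consider the paths in $G_i$ with at most $\rho$ edges that
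start at the node containing $v$ and in which all nodes except possibly the last
are low. Let $B_i(v)$ be the set of their last nodes. Then
$|B_i(v)|\leq2\Delta^\rho$.

Every name in the items of level $i$ of the certificate of $v$ is the name of a
node in $B_i(v)$. Indeed, the sets $L_i(v)$ and $J_i(v)$ are stored only when
the node containing $v$ is low. A card shows a connected set of at most $\rho$
low nodes together with its neighbors. This includes the final card, as
$\Delta\geq\rho$.

\begin{lemma}\label{lem:closed}
If $i<\ell(v)$, then every node of $B_i(v)$ has a parent, and this parent
belongs to $B_{i+1}(v)$.
\end{lemma}

\begin{proof}
Let $U$ be the node of level $i$ containing $v$. Consider a path from $U$ to a
node $W$, as in the definition of $B_i(v)$. Suppose that a node of this path
lies in a deleted piece. Then the path is low up to and including that node. By
Observation~\ref{obs:low}, the node $U$ lies in the same piece, which
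contradicts $i<\ell(v)$.

So all nodes of the path have parents, and consecutive parents are equal or
adjacent. By Observation~\ref{obs:low}, the parents of low nodes are low. Among
these parents we therefore find a path witnessing that the parent of $W$ is in
$B_{i+1}(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
By Lemma~\ref{lem:sound} and the remark before it, the checks define a proof
labeling scheme for $\calC$. It remains to encode the certificate of a vertex $v$.

The identifiers, the address, the depth, and $R$ take $\Oh(\log N)$ bits. Next,
list the names of the nodes of $B_{\ell(v)}(v)$ in full. There are $\Oh(1)$ of
them, and each takes $\Oh(\log N+R)$ bits.

For $i=\ell(v)-1,\dots,0$, list the nodes of $B_i(v)$ as follows. For each node,
give the position of its parent in the list for $B_{i+1}(v)$, and its number as
a child. This is possible by Lemma~\ref{lem:closed}. It takes $\Oh(1)$ bits per
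level, and it determines the full names.

Finally, write the items of level $i$ with each name replaced by its position in
the list for $B_i(v)$. This again takes $\Oh(1)$ bits per level. The total
length is $\Oh(\log N+R)=\Oh(\log N)$.
\end{proof}

\subsection{Annotated graphs}

\begin{proof}[Proof of Corollary~\ref{cor:torso}]
We may assume that $\calC$ is nonempty. Let $(G,S)\in\calC^\bullet$ be witnessed
by $S'$. Each vertex is told whether it lies in $S'$. Since $G$ is connected,
$\torso_G(S')$ is connected or has no vertices. Give the vertices of $S'$ their
certificates for this torso from Theorem~\ref{thm:cert}.

For each component $D$ of $G-S'$, the set $N(D)$ is a clique of the torso, so
$|N(D)|<h$. Every $v\in D$ receives the list of the identifiers and certificates
of the vertices of $N(D)$. For each $u\in N(D)$, it also receives its distance
in $G[D]$ to a nearest neighbor of $u$. This takes $\Oh(\log N)$ bits.

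The vertices of $S$ check that they lie in $S'$, and the vertices of $S'$ check
their own identifiers. A vertex $v\notin S'$ checks that its neighbors outside
$S'$ hold the same list, and that its neighbors in $S'$ are listed correctly.
For each entry, it checks that the entry describes one of its neighbors in $S'$,
or that some neighbor outside $S'$ holds a smaller distance for that entry.

If these checks succeed, then the list held in each component $D$ describes
exactly $N(D)$. Hence every vertex of $S'$ learns the certificates of exactly
its neighbors in $\torso_G(S')$. It then runs the checks of
Theorem~\ref{thm:cert}.
\end{proof}

\section{Open problems}\label{sec:open}

Corollary~\ref{cor:torso} covers only the classes of the form $\calC^\bullet$.
It is natural to ask about all classes closed under the annotated minor relation
of~\cite{torso}.

\begin{problem}
Does every minor-closed class of annotated graphs have a proof labeling scheme
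of size $\Oh(\log n)$?
\end{problem}

The argument in Section~\ref{sec:reduced} gives no explicit constants, so the
dependence on the excluded minor is wide open.

\begin{problem}
Is there a proof labeling scheme for $K_h$-minor-free graphs of size
$h^{\Oh(1)}\log n$?
\end{problem}

\end{document}
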